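# Transient Distributions of Markov Chains in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider computing the distribution at time $t$ of a Markov chain with $n$ states and $m$ possible transitions. Nearly linear time algorithms are known for the stationary distribution of a general chain and for the heat kernel of a reversible one. We show that, for every chain and every initial distribution, the whole distribution at time $t$ can be computed to $\ell_1$ error $\varepsilon$ in $m\{\log(nt)/\varepsilon\}^{O(1)}$ arithmetic operations. No reversibility, irreducibility, aperiodicity or mixing condition is needed, and the result extends to continuous time. Repeated squaring with spectral sparsifiers does not suffice, since a spectrally redundant transition may be the only route to a final state. We locate such transitions by an auxiliary computation, protect them, and control the others by entropy inequalities. An almost linear algorithm with subpolynomial dependence on $t/\varepsilon$ would detect triangles in almost quadratic time.

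## 1 Introduction

Large Markov chains are used to describe queues, chemical reactions and the reliability of systems. In many applications the quantity of interest is the distribution at a given time rather than the equilibrium (Stewart, 1994). If $P$ is the transition matrix and $p$ is the initial distribution, this is the row vector
$$p_t=pP^t .$$
Let $P$ have $n$ rows and $m$ nonzero entries. Direct iteration costs $mt$ operations, repeated squaring costs $\log t$ dense matrix products, and a histogram of simulated paths costs about $nt/\varepsilon^2$ for $\ell_1$ error $\varepsilon$. For a sparse chain with $t$ of order $n$, each of these is at least quadratic. We ask whether nearly linear time is possible.

A natural plan is to square $P$ repeatedly and to sparsify each square. The following chain shows what can go wrong. A particle moves along a path of $t$ states, and at each step leaves it for a hub with probability $1/t$. The hub sends the particle to the beginning of one of $w$ further paths of length $t$, chosen uniformly. At time $t$, a constant part of the mass is spread over about $tw$ states, each recording a departure time and a path. In $P^2$, the transitions that skip the hub form a complete bipartite graph with about $tw$ edges. A spectral sparsifier may keep only about $t+w$ of them, and then a constant part of the mass is misplaced.

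Our analysis shows that this is essentially the only obstruction. Follow two quantities along a trajectory: the density of the current distribution, and the probability of reaching a given final state. There are two kinds of steps.

- In the first kind, the density does not fall sharply, or the probability does not rise sharply. Randomly reweighting such steps inside an expander of large degree has little effect.
- In the second kind, both happen, as at the hub. Only a nearly linear number of transitions have to be protected on this account, and they can be found without knowing $p_t$.

For reversible chains, polynomial approximation gives a cost of about $m\sqrt t$ (Sachdeva and Vishnoi, 2013), and the heat kernel can be applied in nearly linear time (Orecchia et al., 2012). For general chains, stationary distributions and PageRank vectors can be computed in nearly linear time (Cohen et al., 2016, 2018). Long walks have also been studied in small space (Ahmadinejad et al., 2020; Yang, 2026) and through local queries (Biswas et al., 2022). The closest work is Ahmadinejad et al. (2023); see also Anand (2026). It sparsifies $P^t$ in nearly linear time and thereby approximates cut probabilities for the chain started *in equilibrium*. To our knowledge, Theorem 2 below is the first nearly linear bound for the whole distribution of a general chain from an arbitrary start.

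Several ingredients come from earlier work. Squaring with sparsification is due to Peng and Spielman (2014). Inequality (2.4) is a form of the unit-circle and singular value approximations of Ahmadinejad et al. (2020, 2023), and the latter paper also proceeds through expanders. Unbiased sampling with exact degrees appears in Cohen et al. (2018), and reweighting by random signs projected onto circulations in Jambulapati et al. (2025). Our use of Markov's inequality for polynomials follows the polynomial method, as in Chen et al. (2024). Entropy increments are a classical means of comparing walks from nearby points; see Benjamini et al. (2015). The steps that lead to an $\ell_1$ guarantee are the scores of Section 3.2 and the splitting in Lemma 2.

Section 2 constructs sparse products that are accurate in expectation. Section 3 uses them to construct sparse products that preserve the distribution itself, and states the main result. Section 4 concerns the dependence on $\varepsilon$, and Section 5 treats continuous time. All proofs are in the supplementary material.

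*Notation.* A *kernel* is a nonnegative, possibly rectangular, matrix whose rows sum to one. It is *binary* if each row has at most two nonzero entries. Distributions are row vectors, functions are column vectors, and inequalities between them are entrywise. We write $\|A\|_\infty$ for the largest $\ell_1$ norm of a row of $A$, and $\delta_u$ for the point mass at $u$. For a positive distribution $\pi$, put
$$\|f\|_\pi^2=\sum_u\pi(u)|f(u)|^2,\qquad \|\mu\|_{1/\pi}^2=\sum_u\mu(u)^2/\pi(u),$$
so that $\|\mu\|_1\le\|\mu\|_{1/\pi}$. Let $n,t\ge2$ and $0<\varepsilon\le1/2$, and set
$$L=\lceil C_0\log(nt/\varepsilon)\rceil,\qquad r=2\lceil L^8/\varepsilon\rceil,\qquad \tau=\exp(-L).$$
Here $C_0$ is a sufficiently large absolute constant, and $C$ denotes absolute constants that do not depend on $C_0$. Each fixed power of $ntr$ that occurs below is then at most $\exp(L/10)$. We count exact real arithmetic operations, square roots, comparisons and random bits.

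## 2 Sparse products that are accurate in expectation

### 2.1 Setting

Let $A=MR$ be a kernel on $U=\{1,\ldots,n\}$, where $M$ is a kernel from $U$ to a set $V$ and $R$ is a kernel from $V$ to $U$. We always have $|V|\le n^3$. Given a positive distribution $\pi$ on $U$, the *flow* of $M$ is
$$W_M(u,v)=\pi(u)M(u,v).$$
Its row sums are $\pi$ and its column sums are $\nu=\pi M$. Points with $\nu(v)=0$ are ignored. We regard a flow $W$ as a weighted bipartite graph on $U\sqcup V$ with edges $e=(u,v)$. For a complex function $x$ on $U\sqcup V$, put
$$\mathcal E_W(x)=\sum_{e=(u,v)}W(e)|x(u)-x(v)|^2 .$$

We use three known algorithms. Each costs $L^{O(1)}$ operations per edge. Their outputs can be tested, by the power method or by a residual, so repetition makes each failure probability at most $\tau$.

**(F1)** The edges of an unweighted graph can be partitioned into subgraphs, called *pieces*, such that each vertex lies in at most $CL$ pieces and each piece $G$ satisfies
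$$\sum_w d_G(w)|x(w)-x_G|^2\le CL^6\sum_{(u,v)\in G}|x(u)-x(v)|^2\quad\text{for all }x. \tag{2.1}$$
Here $d_G$ is the degree in $G$ and $x_G$ is the degree-weighted mean. This follows from Cheeger's inequality and repeated use of the decomposition of Saranurak and Wang (2019), which places half of the edges in disjoint subgraphs of conductance at least $1/(CL^3)$. Summing over coordinates extends (2.1) to functions with values in a Hilbert space.

**(F2)** Given a sign vector $g$ on the edges of a bipartite graph, one can find a vector whose sum at every vertex is exactly zero, within Euclidean distance one of the orthogonal projection of $g$ onto all such vectors. One solves a Laplacian system (Spielman and Teng, 2014) and routes the small residual along a spanning forest.

**(F3)** Given a square kernel $S$, a distribution $q$ and $\alpha\ge\tau$, the solution of $\pi=(1-\alpha)\pi S+\alpha q$ can be found to $\ell_1$ error $\tau$ (Cohen et al., 2016, 2018).

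The propositions of Sections 2 and 3 and Theorem 1 refer to an *ideal version* of the procedures. In it, a failed call to (F1)–(F3) is replaced by a correct answer, and two further repairs, marked below, are made. The proof of Theorem 2 accounts for the difference.

### 2.2 Computation

**Thinning a kernel, given scores.** The input is $M$, together with a score $\sigma(e)\ge0$ for each edge. Start from $W=W_M$, call an edge *active* if $W(e)\ge\tau$, and let $a$ be the number of active edges. While $a>r^9(n+|V|)$, and for at most $CL^3$ rounds, do the following.

1. Group the active edges into dyadic weight classes and apply (F1) to each class. Each piece $G$ has a number $\omega_G$ with $\omega_G\le W(e)<2\omega_G$ on its edges.
2. Call an active edge *free* if both its ends have degree at least $r^6$ in its piece, and it is not among the $\lceil a/4\rceil$ active edges with the largest values of $W(e)\sigma(e)$.
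3. Draw independent signs $g$ on the free edges. Apply (F2) to the free edges, treating the pieces as vertex-disjoint, and call the result $\xi$.
4. Multiply $\xi$ by one further random sign. Add $\omega_G\xi(e)/(10\sqrt L)$ to $W(e)$ for each free edge $e$ of each piece $G$.

The output $B$ is the kernel whose flow is the final $W$. The first repair is to put $\xi=0$ after step 3 unless, for every piece $G$,
$$\max_{e\in G}|\xi(e)|\le5\sqrt L,\qquad \Big\|\Big(\frac{\xi(u,v)}{\sqrt{d_G(u)d_G(v)}}\Big)_{(u,v)\in G}\Big\|_{\rm op}\le\frac{5\sqrt L}{r^3}. \tag{2.2}$$
Thus a round changes no weight by more than a half of its value.

**Replacing a kernel by an average of $k$ runs.** Put $M_0=M$. For $j=1,\ldots,k$, choose scores, which may depend on the earlier runs. Thin the *original* kernel $M$ with these scores to obtain $B_j$, and put
$$M_j=M_{j-1}+(B_j-M)/k. \tag{2.3}$$
Finally *trim* $M_k$: replace the part of its flow formed by the entries below $\tau$ by a nonnegative matrix with the same row and column sums and at most $n+|V|$ nonzero entries. The northwest corner rule does this in linear time. We use only $k=r$ and $k=r^3$.

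**Forming a product.** A kernel with $m'$ nonzero entries is a product of logarithmically many binary kernels, with intermediate sets of size at most $m'$. To see this, remember the starting point, reveal the destination one binary digit at a time, and then forget the starting point.

Now let $A=S_1\cdots S_l$ be a product of $l\le L$ binary kernels. Start from $M=I$. For $i=1,\ldots,l$, multiply $M$ by $S_i$, which at most doubles its number of nonzero entries, and then replace $M$ as above, with $R=S_{i+1}\cdots S_l$. The final $M$ is called the *sparse product* $Q$.

### 2.3 Theoretical properties

**Proposition 1.** *For any scores, the successive flows in the thinning procedure form a martingale with constant row and column sums. For every complex $x$,*
$$\Big|\sum_{e=(u,v)}\{W_B(e)-W_M(e)\}\,\overline{x(u)}\,x(v)\Big|\le\frac1r\,\mathcal E_{W_M}(x). \tag{2.4}$$
*With probability at least $1-\tau$, at most $r^9(n+|V|)$ edges are active at the end.*

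Consequently $\pi A$ is unchanged by every step above. Moreover, unless a run fails, a replacement leaves at most $(kr^9+1)(n+|V|)$ nonzero entries. To compare powers we need the following condition.

**Condition 1.** *$\min_u\pi(u)\ge1/(8nt)$, and $\pi A\le\gamma\pi$ for some $\gamma\in[1,3]$.*

Condition 1 concerns a weight that we construct, so it places no restriction on the chain. By Jensen's inequality it gives $\|Af\|_\pi^2\le\|Rf\|_\nu^2\le\gamma\|f\|_\pi^2$.

**Proposition 2.** *Let Condition 1 hold, and let $Q$ be the sparse product formed with $k=r^3$ and all scores zero.*

*(i) If $s\le t$ and $\gamma^s\le3$, then $\|\mathbb E(Q^s)-A^s\|_\infty\le CL^5/r^3$.*

*(ii) For all $\Gamma\ge\gamma+1/t$ and all $f$,*
$$\Gamma\|f\|_\pi^2-\|Af\|_\pi^2\le(1+CL/r)\big(\Gamma\|f\|_\pi^2-\|Qf\|_\pi^2\big).$$

**Remark 1.** Part (i) does not say that $pQ^s$ is close to $pA^s$. A random distribution with the correct mean can be concentrated on very few states. We use Proposition 2 only to find the edges that need protection.

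## 3 Sparse products that preserve the distribution

### 3.1 Setting

Fix an initial distribution $p$ and a power of two $b$ with $T=r^2b\le t$. We aim to preserve $pA^s$ at most of the times $s=b,2b,\ldots,T$. Let $\mathbf u$ be the uniform distribution on $U$.

**Condition 2.** *$\pi A+(p+\mathbf u)/(4T)\le(1+1/T)\pi$.*

Condition 2 implies Condition 1 with $\gamma=1+1/T$. Iterating $\pi\ge\gamma^{-1}\{p/(4T)+\pi A\}$ also gives
$$\sum_{s<T}pA^s\le12\,T\pi. \tag{3.1}$$
Since the condition involves $A$ only through $\pi A$, it holds for all the intermediate kernels in a sparse product.

Such a $\pi$ is easy to find. Let $\pi^*$ solve $(1+1/T)\pi^*=\pi^*A+(p+\mathbf u)/(2T)$. Every distribution within $1/(12nT)$ of $\pi^*$ in $\ell_1$ satisfies Condition 2. When $A$ is the square of a sparse kernel, apply (F3) to the chain that alternates between two copies of $U$, with $(1-\alpha)^{-2}=1+1/T$ and $q=(p+\mathbf u)/2$ on the first copy. The restriction of the solution to that copy is proportional to $\pi^*$.

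### 3.2 Determination of the scores

Consider run $j$ of a replacement with $k=r$, and write $M'=M_{j-1}$, $A'=M'R$ and $b=2^\kappa$. Draw fair bits $\beta_0,\ldots,\beta_{\kappa-1}$. Keeping them fixed, make $r^3$ independent trials as follows.

1. Put $Q_0=A'$. For $i<\kappa$, let $Q_{i+1}$ be the sparse product for $Q_i^2$ in Proposition 2, using the same $\pi$.
2. Put $H=Q_0^{\beta_0}\cdots Q_{\kappa-1}^{\beta_{\kappa-1}}$, draw $f(u)=\pm\pi(u)^{-1/2}$ with independent signs, and compute $Hf$.

The score of $e=(u,v)$ is
$$\sigma(e)=2\sum_{\text{trials}}\{(RHf)(v)-(A'Hf)(u)\}^2. \tag{3.2}$$
It measures how much the choice of $v$ from $u$ still matters after a random number of steps below $b$. The second repair, specified in Section C, raises a score that is atypically small.

### 3.3 Computation

The algorithm maintains a distribution $p$ and a remaining time $t'$, initially $t$. While $t'\ge2r^2$, it carries out the following *phase*.

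1. Let $K$ be the largest integer with $r^22^K\le t'$, and put $P_0=P$.
2. For $\ell=1,\ldots,K$, take $A=P_{\ell-1}^2$ and $b=2^{K-\ell}$, and find $\pi$ satisfying Condition 2. Let $P_\ell$ be the sparse product for $A$, formed with $k=r$ and the scores (3.2).
3. Draw $i$ uniformly from $\{r^2/2+1,\ldots,r^2\}$. Replace $p$ by $pP_K^i$ and $t'$ by $t'-i2^K$.

When $t'<2r^2$, it returns $\hat p=pP^{t'}$, computed directly. The random choice in step 3 makes it unlikely that a phase ends just after the mass has passed through a hub.

### 3.4 Theoretical properties

We first state what the scores certify.

**Proposition 3.** *Let Condition 2 hold.*

*(i) For each edge $e=(u,v)$ and each $b\le s\le T$,*
$$\delta_vR(A')^s-\delta_u(A')^{s+1}=\mu_1+\mu_2,\qquad\text{where }\ \|\mu_1\|_1\le4/r^2,\quad\|\mu_2\|_{1/\pi}^2\le3\sigma(e).$$

*(ii) $\mathbb E\sum_eW_{M'}(e)\sigma(e)\le Cr^3n/b$.*

The factor $1/b$ in (ii) offsets the factor $T$ in (3.1). This is why the number of protected edges depends only logarithmically on the horizon.

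**Theorem 1.** *Let Condition 2 hold, and let $Q$ be the sparse product formed with $k=r$ and the scores (3.2). Then*
$$\frac1{r^2}\sum_{i=1}^{r^2}\mathbb E\|pQ^{ib}-pA^{ib}\|_1\le\frac{CL^5}r .$$

In contrast to Proposition 2, the expectation is now outside the norm. Our main result follows.

**Theorem 2.** *There is a randomized algorithm that, given any $n\times n$ kernel $P$ with $m$ nonzero entries, any distribution $p$, an integer $t\ge2$ and $\varepsilon\in(0,1/2]$, returns a distribution $\hat p$ with*
$$\mathbb E\|\hat p-pP^t\|_1\le\varepsilon$$
*in $m\{\log(nt)/\varepsilon\}^{O(1)}$ operations.*

**Remark 2.** To obtain error $\varepsilon$ with probability $1-\delta$, make $O(\log(1/\delta))$ independent runs with accuracy $\varepsilon/12$, and return an output that is within $2\varepsilon/3$ of more than half of the outputs. The exponent in Theorem 2 is an absolute constant, but it is large. We make no claim about practical speed or bit complexity.

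## 4 Dependence on the accuracy

Ahmadinejad et al. (2023) asked whether a prescribed entry of $P^t$ can be computed to high precision in nearly linear time. The next result gives evidence that it cannot, and hence that the polynomial dependence on $1/\varepsilon$ in Theorem 2 is needed.

**Proposition 4.** *Suppose that one entry of $P^t$ can be computed to additive error $\varepsilon$ in $m^{1+o(1)}(t/\varepsilon)^{o(1)}$ operations for every irreducible $P$. Then a triangle in a graph with $N$ vertices can be detected in $N^{2+o(1)}$ operations.*

The fastest known general method for detecting triangles is matrix multiplication.

## 5 Application to the Kolmogorov forward equation

Let $\mathcal G$ be the generator of a continuous-time chain, with at most $m\ge n$ nonzero entries and largest exit rate $\Lambda$. Its distribution solves $\dot p_t=p_t\mathcal G$. Uniformization costs about $m\Lambda t$ operations, which is prohibitive when fast and slow transitions coexist.

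**Corollary 1.** *For every real $t>0$, the vector $p\exp(t\mathcal G)$ can be computed to expected $\ell_1$ error $\varepsilon$ in $m[\log\{n(2+\Lambda t)\}/\varepsilon]^{O(1)}$ operations.*

---

## Supplementary material

For $a,a'\ge0$ put $\Delta(a,a')=(a-a')^2/(a+a')$, with $\Delta(0,0)=0$. For an edge $e=(u,v)$ and a nonnegative function $x$ on $U\sqcup V$, write $\Delta_e(x)=\Delta\{x(u),x(v)\}$. We begin with three lemmas, which are proved in Sections G–I.

**Lemma 1.** *Let Condition 1 hold, $s\le t$ and $\gamma^s\le3$. In a replacement with $k\le r^3$ runs and arbitrary scores, put $A_j=M_jR$ and*
$$D_j^{(s)}=\sum_{i=0}^{s-1}A_{j-1}^i(B_j-M)R\,A_{j-1}^{s-1-i}.$$
*Let $\tilde A$ be the trimmed $M_k$ multiplied by $R$. Then $\tilde A-A_k$ has norm at most $\tau^{1/2}$, both in $\|\cdot\|_\infty$ and as an operator on $L^2(\pi)$, and*
$$\Big\|\tilde A^s-A^s-\frac1k\sum_{j=1}^kD_j^{(s)}\Big\|_\infty\le\frac{CL^4}k .$$

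**Lemma 2.** *Let $G$ be a bipartite graph satisfying (2.1), and let $x,h$ be nonnegative functions on its vertices. There are functions $\chi$ and $\rho\ge0$ on the vertices such that, for every edge $e=(u,v)$,*
$$|x(u)h(v)-\chi(u)-\chi(v)|\le C\{\rho(u)+\rho(v)\}+12\,\Delta_e(x)\,|h(v)-h(u)|,$$
*and*
$$\sum_wd_G(w)\rho(w)\le CL^6\sum_{e=(u,v)\in G}\{x(u)\Delta_e(h)+h(v)\Delta_e(x)\}.$$

For the third lemma, let $A'=M'R$ satisfy Condition 2, with $\nu=\pi M'$. Fix a horizon $S\le T$. For $s<T$, define the densities
$$x_s(u)=\frac{\{p(A')^s\}(u)}{\pi(u)},\qquad x_s(v)=\frac{\{p(A')^sM'\}(v)}{\nu(v)}.$$
For $s<S$ and a final state $y\in U$, define the probabilities
$$h_{s,y}(u)=(A')^{S-s}(u,y),\qquad h_{s,y}(v)=\{R(A')^{S-s-1}\}(v,y).$$

**Lemma 3.** *We have*
$$\sum_{s<T}\sum_eW_{M'}(e)\Delta_e(x_s)\le CL,\qquad\sum_{s<S}\sum_{e=(u,v)}W_{M'}(e)\,x_s(u)\sum_y\Delta_e(h_{s,y})\le CL .$$

### A Proof of Proposition 1

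The last random sign gives the martingale property, and the row and column sums are preserved by (F2).

Consider one round, conditionally on its pieces and free edges, and let $\Pi$ be the projection in (F2). We first bound the probability of a repair. By Hoeffding's inequality, an entry of $\Pi g$ exceeds $4\sqrt L$ in modulus with probability at most $2\exp(-8L)$.

For a fixed piece, let $X(\xi)$ denote the matrix in (2.2). Then $X(\Pi g)=\sum_eg(e)X(\Pi\mathbf 1_e)$. The matrix $\sum_eX(\Pi\mathbf 1_e)X(\Pi\mathbf 1_e)^\top$ is the sum of $X(z)X(z)^\top$ over an orthonormal basis of the range of $\Pi$. Completing that basis shows that it is at most $\sum_eX(\mathbf 1_e)X(\mathbf 1_e)^\top\preceq r^{-6}I$. The same holds for the transposes.

A $d_1\times d_2$ Rademacher series with both variance matrices bounded by $vI$ has norm above $\lambda$ with probability at most $(d_1+d_2)\exp\{-\lambda^2/(2v)\}$ (Tropp, 2012). Take $\lambda=4\sqrt L/r^3$. The error in (F2) adds at most $1$ to an entry and at most $r^{-6}$ to the operator norm. Hence (2.2) fails with probability at most $\tau$. We also record that, for every fixed vector $z$,
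$$\mathbb E\langle z,\xi\rangle^2\le2\,\mathbb E\langle z,\Pi g\rangle^2+2\|z\|_2^2\le4\|z\|_2^2. \tag{A.1}$$

**Proof of (2.4).** Since $\xi$ sums to zero at each vertex of a piece $G$, we may subtract $x_G$ from $x$ in $\sum_{e\in G}\xi(e)\overline{x(u)}x(v)$. By (2.2) and (2.1), the change $Z$ of the current flow $W$ therefore satisfies
$$\Big|\sum_eZ(e)\overline{x(u)}x(v)\Big|\le CL^6r^{-3}\,\mathcal E_W(x).$$
As $Z$ has zero row and column sums,
$$\mathcal E_{W+Z}(x)-\mathcal E_W(x)=-2\,\mathrm{Re}\sum_eZ(e)\overline{x(u)}x(v). \tag{A.2}$$
Thus $\mathcal E_W\le2\mathcal E_{W_M}$ throughout the $CL^3$ rounds. Summing over the rounds gives (2.4), because $CL^9r^{-3}\le1/r$.

**Termination.** There are at most $2L$ weight classes, so the pieces have at most $CL^2(n+|V|)$ vertices in total. Hence
$$\operatorname{rank}\Pi\ge\tfrac34a-1-(r^6+1)CL^2(n+|V|)\ge a/2 ,$$
and $\mathbb E\|\xi\|_2^2\ge a/4-1-a\tau\ge a/5$.

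Let $\Phi$ be the sum of $\log\{2W(e)/\tau\}$ over the active edges, and put $\Phi=0$ once $a\le r^9(n+|V|)$. An edge that has just become inactive has weight at least $\tau/2$, so omitting its term does not increase $\Phi$. Averaging over the last sign and using $\log(1-z^2)\le-z^2$, we see that a round decreases $\Phi$ in expectation by at least $\mathbb E\|\xi\|_2^2/(800L)$. Since $\Phi\le a(L+1)$, each round multiplies $\mathbb E\Phi$ by at most $1-1/(CL^2)$. After $CL^3$ rounds, with the constant large enough, $\mathbb E\Phi\le\tau\log2$. If the procedure has not stopped, then $\Phi\ge\log2$. Markov's inequality completes the proof. $\square$

### B Proof of Proposition 2

Given the past, $\mathbb EB_j=M$, so each $D_j^{(s)}$ has mean zero. Part (i) follows by applying Lemma 1 to each of the at most $L$ replacements.

For (ii), consider one replacement and put $h=Rf$. Minimizing over the values of $x$ on $U$ gives
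$$\min_{x:\,x|_V=h}\mathcal E_{W_M}(x)=\|h\|_\nu^2-\|Mh\|_\pi^2, \tag{B.1}$$
and the minimum is attained at $x|_U=Mh$. The kernel $M_k$ is the average of the $B_j$, so it satisfies (2.4). By (A.2), the right side of (B.1) for $M_k$ is at least $1-2/r$ times that for $M$. Adding the nonnegative quantity $\Gamma\|f\|_\pi^2-\|h\|_\nu^2$, we obtain
$$\Gamma\|f\|_\pi^2-\|A_kf\|_\pi^2\ge(1-2/r)\big(\Gamma\|f\|_\pi^2-\|Af\|_\pi^2\big).$$
The last bracket is at least $\|f\|_\pi^2/t$. By Lemma 1, trimming changes the left side by at most $C\tau^{1/2}\|f\|_\pi^2\le\|f\|_\pi^2/(rt)$. Each replacement thus loses a factor of at most $1-3/r$, which proves (ii). $\square$

### C Proof of Proposition 3

Since $\pi Q_{i+1}=\pi Q_i^2$, induction gives $\pi Q_i\le(1+1/T)^{2^i}\pi$. Hence $Q_i^2$ satisfies Condition 1 with $\gamma=(1+1/T)^{2^{i+1}}$ for each $i<\kappa$.

**Proof of (i).** Condition on the bits and put $s_0=\sum_i\beta_i2^i<b$. The matrices
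$$Q_0^{\beta_0}\cdots Q_{i-1}^{\beta_{i-1}}\,Q_i^{\lfloor s_0/2^i\rfloor},\qquad i=0,\ldots,\kappa,$$
run from $(A')^{s_0}$ to $H$. Passing from one to the next replaces the power $\lfloor s_0/2^{i+1}\rfloor$ of $Q_i^2$ by the same power of $Q_{i+1}$. By Proposition 2(i), applied conditionally on $Q_0,\ldots,Q_i$,
$$\|\mathbb EH-(A')^{s_0}\|_\infty\le CL^6/r^3\le r^{-2}. \tag{C.1}$$

For $e=(u,v)$ let $Y_e=(\delta_vR-\delta_uA')H$. Then $\|Y_e\|_1\le2$, and the terms of (3.2) are $(Y_ef)^2$. Choose $q_e\ge0$, depending on the bits, with
$$\mathbb P(\|Y_e\|_{1/\pi}^2>q_e)\le r^{-2}\le\mathbb P(\|Y_e\|_{1/\pi}^2\ge q_e).$$
Given $H$, the Paley–Zygmund inequality shows that $2(Y_ef)^2\ge\|Y_e\|_{1/\pi}^2$ with probability at least $1/12$. Hence $\sigma(e)\ge q_e$ for all edges, except with probability at most $n^4\exp(-r/12)\le\tau$. The second repair replaces $\sigma(e)$ by $\max\{\sigma(e),q_e\}$.

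Put $\mu_2'=\mathbb E[Y_e\,\mathbf 1\{\|Y_e\|_{1/\pi}^2\le q_e\}]$, so that $\|\mu_2'\|_{1/\pi}^2\le\sigma(e)$. By (C.1), the remainder $\mu_1'=(\delta_vR-\delta_uA')(A')^{s_0}-\mu_2'$ has $\ell_1$ norm at most $4/r^2$. Multiply both vectors by $(A')^{s-s_0}$. This does not increase the $\ell_1$ norm. By duality with $\|A'f\|_\pi^2\le(1+1/T)\|f\|_\pi^2$, it increases $\|\cdot\|_{1/\pi}^2$ by a factor of at most $3$.

**Proof of (ii).** Put $\Gamma_i=(1+2/T)^{2^i}$ and $\mathcal F_i(g)=\Gamma_i\|g\|_\pi^2-\|Q_ig\|_\pi^2\ge0$. By Proposition 2(ii),
$$\mathcal F_i(g)+\mathcal F_i(Q_ig)\le\Gamma_i\mathcal F_i(g)+\mathcal F_i(Q_ig)=\Gamma_{i+1}\|g\|_\pi^2-\|Q_i^2g\|_\pi^2\le(1+CL/r)\,\mathcal F_{i+1}(g).$$
The $Q_i$ do not depend on the bits. Averaging successively over $\beta_0,\beta_1,\ldots$, and using $\|f\|_\pi^2=n$, we get
$$\mathbb E\,\mathcal F_0(Hf)\le2^{-\kappa}(1+CL/r)^\kappa\,\Gamma_\kappa n\le Cn/b .$$
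By (B.1), $\sum_eW_{M'}(e)(Y_ef)^2=\|RHf\|_\nu^2-\|A'Hf\|_\pi^2\le\mathcal F_0(Hf)$. Finally, given the bits, $q_e\le r^2\,\mathbb E\|Y_e\|_{1/\pi}^2=r^2\,\mathbb E(Y_ef)^2$. The repaired score therefore has mean at most $(2r^3+r^2)\mathbb E(Y_ef)^2$, and (ii) follows. $\square$

### D Proof of Theorem 1

There are at most $L$ replacements. By Lemma 1 with $k=r$, it suffices to show that in each run $j$, conditionally on the past,
$$\frac1{r^2}\sum_{i=1}^{r^2}\mathbb E\|pD_j^{(ib)}\|_1\le\frac{CL^4}r. \tag{D.1}$$

Take $M'=M_{j-1}$ and $S=ib$, and use the notation of Lemma 3. Then
$$(pD_j^{(S)})(y)=\sum_{e=(u,v)}\{W_{B_j}(e)-W_M(e)\}\sum_{s<S}x_s(u)h_{s,y}(v).$$
This is a sum over at most $CL^3$ rounds. Let $\zeta(y)$ be the contribution of one round, taken to be zero if the procedure has stopped. We show that $\mathbb E\|\zeta\|_1\le CL/r$ on average over $i$.

Let $W$ be the flow at the start of the round. The functions $x_s$ and $h_{s,y}$ and the scores are fixed before the run begins. By Proposition 1 and (2.3),
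$$\mathbb E(W\mid\sigma)=W_M\le r\,W_{M'}. \tag{D.2}$$

Apply Lemma 2 to each piece and each pair $(x_s,h_{s,y})$. The terms $\chi(u)+\chi(v)$ do not contribute to $\zeta(y)$, because $\xi$ sums to zero at each vertex of each piece. The ends of a free edge have degree at least $r^6$, so
$$\Big[\sum_{e\in G\text{ free}}\{\rho(u)+\rho(v)\}^2\Big]^{1/2}\le\Big\{2\sum_{w:\,d_G(w)\ge r^6}d_G(w)\rho(w)^2\Big\}^{1/2}\le\frac{\sqrt2}{r^3}\sum_wd_G(w)\rho(w).$$
By (A.1) and the triangle inequality, the expectation of $\|\zeta\|_1$ given $W$, the pieces and the free edges is at most $C(\mathrm I+\mathrm{II})$. Here, since $\sum_yh_{s,y}(v)=1$,
$$\mathrm I=\frac{L^6}{r^3}\sum_{s<S}\sum_eW(e)\Big\{x_s(u)\sum_y\Delta_e(h_{s,y})+\Delta_e(x_s)\Big\},$$
$$\mathrm{II}=\sum_y\Big[\sum_{e\text{ free}}W(e)^2\Big\{\sum_{s<S}\Delta_e(x_s)\,|h_{s,y}(v)-h_{s,y}(u)|\Big\}^2\Big]^{1/2}.$$
By (D.2) and Lemma 3, $\mathbb E\,\mathrm I\le CL^7/r^2\le CL/r$.

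As a vector in $y$, the difference $h_{s,y}(v)-h_{s,y}(u)$ equals $\delta_vR(A')^{S-s-1}-\delta_u(A')^{S-s}$. For $s<S-b$, write it as $\mu_1+\mu_2$ by Proposition 3(i). Then $\mathrm{II}\le\mathrm{II}_0+\mathrm{II}_1+\mathrm{II}_2$, where $\mathrm{II}_0$ collects the times $S-b\le s<S$, and the other two terms collect the vectors $\mu_1$ and $\mu_2$. Put $\alpha(e)=\sum_{s<T}\Delta_e(x_s)$. By (D.2) and Lemma 3,
$$\mathbb E\sum_eW(e)\alpha(e)\le CrL. \tag{D.3}$$

**The term $\mathrm{II}_0$.** Bounding the Euclidean norm over edges by the sum gives
$$\mathrm{II}_0\le2\sum_eW(e)\sum_{(i-1)b\le s<ib}\Delta_e(x_s).$$
Neither $W$ nor $x_s$ depends on $i$. By (D.3), the average of $\mathbb E\,\mathrm{II}_0$ over the $r^2$ values of $i$ is at most $CL/r$.

**The term $\mathrm{II}_1$.** In the same way, $\mathrm{II}_1\le4r^{-2}\sum_eW(e)\alpha(e)$. Hence $\mathbb E\,\mathrm{II}_1\le CL/r$.

**The term $\mathrm{II}_2$.** By $\|\cdot\|_1\le\|\cdot\|_{1/\pi}$ and the triangle inequality in $s$,
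$$\mathrm{II}_2^2\le3\sum_{e\text{ free}}W(e)^2\alpha(e)^2\sigma(e).$$
By (3.1) for $A'$, we have $\sum_{s<T}x_s(u)\le12T$. The same bound holds at $v$, since $x_s(v)$ is an average of the values $x_s(u)$ with weights that do not depend on $s$. Thus $\alpha(e)\le24T$. By step 2 of the thinning procedure, every free edge satisfies
$$W(e)\sigma(e)\le\frac4{r^9n}\sum_{e'}W(e')\sigma(e').$$
The Cauchy–Schwarz inequality, (D.2), (D.3) and Proposition 3(ii) now give
$$\mathbb E\,\mathrm{II}_2\le C\Big\{\frac T{r^9n}\cdot\frac{r^4n}b\cdot rL\Big\}^{1/2}=\frac{C\sqrt L}r ,$$
because $T=r^2b$.

Adding the four bounds and summing over the rounds proves (D.1). $\square$

### E Proof of Theorem 2

**Error.** Consider a phase of the ideal version. The difference $pP_K^i-pP^{i2^K}$ is the sum over $\ell\le K$ of
$$pP_\ell^{\,i2^{K-\ell}}-p(P_{\ell-1}^2)^{i2^{K-\ell}}.$$
The index $i$ is independent of the $P_\ell$ and uniform on half of $\{1,\ldots,r^2\}$. By Theorem 1, the expected $\ell_1$ norm of the difference is at most $CL^6/r$.

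Multiplication by the remaining power of $P$ does not increase this error, so the errors of the phases add. Since $i2^K>t'/4$, there are at most $CL$ phases. The total expected error is at most $CL^7/r\le\varepsilon/2$.

**Cost.** In every case $|V|\le n^2$ in step 2 of a phase, and $|V|\le n^3$ inside a score computation, as assumed in Section 2.1. Suppose that no repair is needed and that every run of the thinning procedure stops. A replacement then leaves $r^{O(1)}(n+|V|)$ nonzero entries. The last replacement in a product has $|V|\le n$, so each $P_\ell$ and each $Q_i$ with positive index has $r^{O(1)}n$ nonzero entries. In particular, sizes do not accumulate from one squaring to the next.

The products inside a score computation use zero scores, so there is no further nesting. Hence all matrices have $r^{O(1)}m$ nonzero entries. There are $r^{O(1)}$ calls in total to (F1)–(F3), to matrix-vector multiplication and to the other elementary steps. The cost is therefore $mr^{O(1)}$.

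The actual algorithm makes no repairs. It returns the initial distribution if it exceeds this budget, meets an invalid intermediate result, or produces a vector that is not a distribution. It agrees with the ideal version except with probability $r^{O(1)}\tau\le\varepsilon/4$. This adds at most $\varepsilon/2$ to the expected error. $\square$

### F Proofs of Proposition 4 and Corollary 1

For Proposition 4, take a graph on $\{1,\ldots,N\}$ without isolated vertices. Define a chain with the following stages.

1. From a state $o$, choose a uniformly random ordered edge $(i,k)$ and move to a state $(i,k)$.
2. Count down through $(i,k-1),\ldots,(i,0)$.
3. Choose a uniformly random neighbour $j$ of $i$ and move to a state $[j]$.
4. Choose a uniformly random neighbour $k'$ of $j$, move to a state $z_{N-k'}$, and count down to $z_0$.
5. Return to $o$ along a path of $N+3$ further states.

After unreachable states are deleted, the chain is irreducible and has $O(N^2)$ transitions. It first reaches $z_0$ at time $N+3+k-k'$. Hence $P^{N+3}(o,z_0)$ is zero if the graph has no triangle, and at least $N^{-4}$ otherwise. Take $\varepsilon=N^{-4}/3$. $\square$

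For Corollary 1, let $N=\lceil(2+2\Lambda t)^2/\varepsilon\rceil$. Then $P=I+t\mathcal G/N$ is a kernel. Since $\|\mathcal G\|_\infty\le2\Lambda$, Taylor's formula gives $\|\exp(t\mathcal G/N)-P\|_\infty\le2(\Lambda t/N)^2$. Therefore $\|\exp(t\mathcal G)-P^N\|_\infty\le\varepsilon/2$. Apply Theorem 2 with horizon $N$ and accuracy $\varepsilon/2$. $\square$

### G Proof of Lemma 1

Trimming changes the flow by at most $2n^4\tau$ in entrywise $\ell_1$ norm. Hence both norms of $\tilde A-A_k$ are at most $2n^4\tau/\min\pi\le\tau^{1/2}$. In particular $\|\tilde A^s-A_k^s\|_\infty\le t\tau^{1/2}\le1/k$.

Let $\mathcal C$ be the convex set of kernels $B$ that satisfy $\pi B=\nu$ and (2.4). It contains $M$ and the $B_j$, and therefore the $M_j$. Fix $u\in U$ and a real $f$ with $|f|\le1$, and put $F(X)=\{(XR)^sf\}(u)$. Let $q_X$ be the Hessian of $F$ at $X$, regarded as a quadratic form. We show below that
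$$|q_X(Y-X)|\le8L^4\qquad\text{for all }X,Y\in\mathcal C. \tag{G.1}$$
The parallelogram identity then gives
$$|q_X(B_j-M)|=\big|2q_X(B_j-X)+2q_X(M-X)-4q_X\{(B_j+M)/2-X\}\big|\le64L^4 .$$
By Taylor's formula on the segment from $M_{j-1}$ to $M_j$,
$$|F(M_j)-F(M_{j-1})-k^{-1}(D_j^{(s)}f)(u)|\le32L^4/k^2 .$$
Summing over $j$ and maximizing over $u$ and $f$ proves the lemma.

**Proof of (G.1).** For complex $|z|\le2$, the matrix $X_z=(1-z)X+zY$ satisfies (2.4) with $5/r\le1/2$ in place of $1/r$. Let $x$ equal $g$ on $U$ and $h$ on $V$, where $g$ and $h$ are complex. Since
$$\mathcal E_{W_M}(x)=\|g\|_\pi^2+\|h\|_\nu^2-2\,\mathrm{Re}\langle g,Mh\rangle_\pi ,$$
we obtain $2\,\mathrm{Re}\langle g,X_zh\rangle_\pi\le\|g\|_\pi^2+\|h\|_\nu^2$. Thus $X_z$ is a contraction from $L^2(\nu)$ to $L^2(\pi)$.

It follows that the polynomial $\varphi(z)=F(X_z)$ is bounded by $(\gamma^s/\min\pi)^{1/2}\le2^L$ for $|z|\le2$. By Cauchy's estimate, its coefficient of $z^i$ is at most $2^{L-i}$ in modulus. On $[0,1]$ we have $|\varphi|\le1$, since $X_z$ is a kernel there. The truncation of $\varphi$ at degree $L$ is therefore bounded by $2$ on $[0,1]$.

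Markov's inequality states that $\max_{[0,1]}|\psi'|\le2L^2\max_{[0,1]}|\psi|$ for polynomials $\psi$ of degree at most $L$. Applying it twice to the truncation gives $|\varphi''(0)|\le8L^4$, which is (G.1). $\square$

### H Proof of Lemma 2

For $a\ge0$ define $\psi_a\in L^2(0,\infty)$ by $\psi_a(\theta)=\sqrt2\,a\exp(-a\theta)$. Then
$$\|\psi_a\|^2=a,\qquad\|\psi_a-\psi_{a'}\|^2=\Delta(a,a'),\qquad\langle\psi_a,\psi_{a'}\rangle=\sqrt{aa'}\,c(a,a'),$$
where $c(a,a')=2\sqrt{aa'}/(a+a')\le1$ and $c(0,0)=0$. Put $\Psi(w)=\psi_{x(w)}\otimes\psi_{h(w)}$. Changing one factor at a time gives
$$\|\Psi(u)-\Psi(v)\|^2\le2x(u)\Delta_e(h)+2h(v)\Delta_e(x).$$
By averaging over a vertex $w_0$ chosen in proportion to its degree, we find $w_0$ for which $\rho(w)=\|\Psi(w)-\Psi(w_0)\|^2$ satisfies
$$\sum_wd_G(w)\rho(w)\le2\sum_wd_G(w)\|\Psi(w)-\Psi_G\|^2 .$$
Together with (2.1), this proves the second assertion.

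For the first, write $x_0=x(w_0)$, $h_0=h(w_0)$, $g=xh$ and $g_0=x_0h_0$. Expanding the square and using $2\sqrt{gg_0}\le g+g_0$, we get
$$\rho(w)\ge\{g(w)+g_0\}\big[1-c\{x(w),x_0\}\,c\{h(w),h_0\}\big].$$
Call $w$ *near* if $g_0>0$ and both $x(w)/x_0$ and $h(w)/h_0$ lie in $[1/2,2]$, and *far* otherwise. We have $1-c(\lambda,1)\ge(\lambda-1)^2/18$ on $[1/2,2]$, and $1-c(\lambda,1)\ge1/18$ outside it. Hence
$$18\rho(w)\ge g_0\max\Big\{\Big(\frac{x(w)}{x_0}-1\Big)^2,\Big(\frac{h(w)}{h_0}-1\Big)^2\Big\}\quad\text{if $w$ is near},$$
and $18\rho(w)\ge g(w)+g_0$ if $w$ is far.

Put $\chi(u)=x(u)h_0$ for near $u\in U$, put $\chi(v)=x_0h(v)-g_0$ for near $v\in V$, and put $\chi=0$ at far vertices. If both ends of $e$ are near, then
$$|x(u)h(v)-\chi(u)-\chi(v)|=|x(u)-x_0|\,|h(v)-h_0|\le18\sqrt{\rho(u)\rho(v)} .$$

Suppose that at least one end is far. Then $g_0$, $g(u)$, $g(v)$, $|\chi(u)|$ and $|\chi(v)|$ are all at most $C\{\rho(u)+\rho(v)\}$, and it remains to bound $x(u)h(v)$. If $x(u)\le2x(v)$, it is at most $2g(v)$. If $h(v)\le2h(u)$, it is at most $2g(u)$. Otherwise $x(u)\le6\Delta_e(x)$ and $h(v)\le2|h(v)-h(u)|$, which gives the last term in the lemma. $\square$

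### I Proof of Lemma 3

Write $\mathrm{KL}$ for relative entropy. For distributions $\mu$ and $\mu'$,
$$\sum\Delta(\mu,\mu')\le2\sum(\sqrt\mu-\sqrt{\mu'})^2\le2\,\mathrm{KL}(\mu\|\mu'). \tag{I.1}$$

Put $p_s=p(A')^s$. Both $W_{M'}(e)x_s(u)$ and $W_{M'}(e)x_s(v)$ are distributions on the edges, and their relative entropy is $\mathrm{KL}(p_s\|\pi)-\mathrm{KL}(p_sM'\|\nu)$. By the data processing inequality and Condition 2,
$$\mathrm{KL}(p_sM'\|\nu)\ge\mathrm{KL}(p_{s+1}\|\pi A')\ge\mathrm{KL}(p_{s+1}\|\pi)-1/T .$$
By (I.1) and telescoping, the first sum in the lemma is at most $2\,\mathrm{KL}(p\|\pi)+2\le2\log(8nt)+2$.

For the second sum, let $X_0,V_0,X_1,V_1,\ldots,X_S$ be the Markov chain that starts from $p$ and moves alternately by $M'$ and $R$. The vectors $h_{s,\cdot}(u)$ and $h_{s,\cdot}(v)$ are the conditional distributions of $X_S$ given $X_s=u$ and given $V_s=v$. The pair $(X_s,V_s)$ has distribution $W_{M'}(e)x_s(u)$. Writing $\mathsf H$ for Shannon entropy, (I.1) bounds the term with index $s$ by
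$$2\{\mathsf H(X_S\mid X_s)-\mathsf H(X_S\mid V_s)\}\le2\{\mathsf H(X_S\mid X_s)-\mathsf H(X_S\mid X_{s+1})\}.$$
These bounds add up to at most $2\log n$. $\square$
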